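\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\BB}{\mathrm{Box}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{The local limit theorem on nilpotent Lie groups\\ and the second moment condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The central limit theorem for random walks on a simply connected nilpotent Lie group holds under a finite second moment, whereas the local limit theorem is known under a moment whose order grows with the dimension. It is proved here that the second moment suffices for every centered aperiodic walk, and for aperiodic walks with arbitrary drift on Carnot groups and on groups of step at most three. No density or Cram\'er condition is assumed, and the convergence is uniform under all left and right translations. A total variation form of the theorem holds for every group and every drift. The pointwise form does not: for each $p$ we construct a walk with drift and with finite $p$th moment, on a group of step four, for which it fails.
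\end{abstract}

\section{Introduction}
\subsection{The problem and background}
\subsubsection{The problem}
Let $G$ be a simply connected nilpotent Lie group, let $x_1,x_2,\dots$ be independent elements of $G$ with law $\mu$, and put $S_n=x_1\cdots x_n$. We call $\mu$ \emph{aperiodic} if its image $\bar\mu$ in the vector space $G/[G,G]$ is not supported in a coset of a proper closed subgroup. The mean of $\bar\mu$ is the \emph{drift}, and $\mu$ is \emph{centered} if the drift is zero. Let $X$ be a lift of the drift to the Lie algebra. When $\mu$ has a finite second moment, a suitable dilation of $S_ne^{-nX}$ converges in law to a measure with a density $u$. The local limit theorem is the assertion that
\begin{equation}\label{eq:llt}
 \lim_{n\to\infty}n^{D/2}\,\E f(S_ne^{-nX})=u(0)\int_Gf
 \qquad\text{for } f\in C_c(G),
\end{equation}
where $D$ is the homogeneous dimension defined below. For $G=\R^d$ no further hypothesis is needed, by Stone's theorem \cite{Stone}. The problem is whether the same is true for nilpotent $G$.

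\subsubsection{Background}
Alexopoulos \cite{Alex} proved a local limit theorem for centered measures with a compactly supported continuous density. Singular measures are harder, because convolution with them has no smoothing effect. Breuillard \cite{Br} treated centered, compactly supported aperiodic measures on the Heisenberg group. Diaconis and Hough \cite{DH} introduced a method which estimates the Fourier transform by permuting increments, and Hough \cite{Hough} extended it to all nilpotent Lie groups, for centered, compactly supported measures satisfying Cram\'er's condition.

The most general results known to us are those of B\'enard and Breuillard. They proved the central limit theorem for arbitrary drift under a second moment \cite{BB1}. They also proved \eqref{eq:llt} for all aperiodic measures with a moment of order $2(\dim G)^2$, uniformly under two-sided translations in a range of moderate deviations \cite{BB2}.

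\subsubsection{Our results}
The answer depends on the position of the drift in the Lie algebra. Under an algebraic condition, which always holds for centered walks, for Carnot groups and for groups of step at most three, the central limit theorem alone implies the local one, uniformly under \emph{all} two-sided translations (Theorem~\ref{thm:main}). A total variation statement follows for every group and every drift (Corollary~\ref{cor:main}). On the other hand, no moment of fixed order implies \eqref{eq:llt} on all groups of step four (Theorem~\ref{thm:example}). Some dependence of the order on the group, as in \cite{BB2}, is therefore unavoidable. We do not treat lattice walks, and we obtain no rate of convergence.

The proof uses no Fourier analysis. The smoothed law of the walk, viewed as a function of space and time, is almost invariant under translation by a typical piece of trajectory. From commutators of such pieces we build a grid of small mesh and of diameter comparable with the spread of $S_n$. A random point of this grid can be inserted in the middle of the product at little cost, and can then be replaced by a random variable with a density.

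Several general ideas are borrowed. The upper bound follows Nash \cite{Nash}, with the averaging argument of Coulhon and Saloff-Coste \cite{CSC}. Almost invariance is read off from the increments of a monotone quantity, as in the entropy method of \cite{BDKY}. Commutators of a time shift with spatial shifts go back to H\"ormander \cite{Hor}. Deducing a local theorem from a central limit theorem and a regularity estimate is a familiar scheme; see \cite{CH}. The weight filtration is that of \cite{BB1}.

\subsection{Notation}
We identify $G$ with its Lie algebra $\g$ by the exponential map. Let $\g=\g^1\supset\dots\supset\g^{s+1}=0$ be the lower central series, $G^l=\exp\g^l$, $V_l=\g^l/\g^{l+1}$ and $d=\dim V_1$. The image of $x$ in $V_1$ is $\bar x$.

Fix $X\in\g$. Consider a bracket $[y_1,[y_2,\dots,[y_{l-1},y_l]\dots]]$ of elements of $\g$ in which $j$ of the first $l-1$ entries are \emph{marked}, each marked entry being equal to $X$. Its \emph{length} is $l$ and its \emph{weight} is $l+j$. Let $\g^{l,i}$ be the span of the brackets of length at least $l$ and weight at least $i$, and put $\g^{(i)}=\g^{1,i}$. By the Jacobi identity these spaces depend only on $\bar X$, and
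\begin{equation}\label{eq:filtration}
 \g^{(2)}=\g^2,\qquad[\g^{(i)},\g^{(j)}]\subset\g^{(i+j)},\qquad[X,\g^{(i)}]\subset\g^{(i+2)}.
\end{equation}
Any two flags have a common adapted basis. We fix a basis $(e_a)$ and positive integers $l_a\le w_a$ such that $\g^l$ is spanned by the $e_a$ with $l_a\ge l$, and $\g^{(i)}$ by the $e_a$ with $w_a\ge i$. The vectors with $l_a=1$ are $e_1,\dots,e_d$, and we take $X$ in their span. The \emph{$l$th layer} $x^{[l]}\in V_l$ of $x$ consists of its coordinates $x_a$ with $l_a=l$. Lebesgue measure in these coordinates is a bi-invariant Haar measure. Put
\[
 \delta_re_a=r^{w_a}e_a,\qquad D=\sum_aw_a,\qquad |x|=\max_a|x_a|^{1/w_a},\qquad \BB(r)=\{x:|x|\le r\}.
\]
The $p$th moment of $\mu$ is $\int|x|^p\,d\mu$.

Two consequences of the Baker--Campbell--Hausdorff formula will be used.
\begin{description}
\item[(F1)] By \eqref{eq:filtration}, the group laws $x\cdot_ry=\delta_{1/r}(\delta_rx\,\delta_ry)$ and their unipotent linear automorphisms $A_{r,\tau}=\delta_{1/r}\Ad(e^{\tau r^2X})\delta_r$ are polynomial in $x$, $y$, $\tau$ and $1/r$. They have limits $\cdot_\infty$ and $A_{\infty,\tau}$ as $r\to\infty$. In particular, for each $A$ there is $A'$ such that, for $r\ge1$ and $|\tau|\le 1$, the sets $\BB(Ar)\BB(Ar)$ and $\Ad(e^{\tau r^2X})\BB(Ar)$ lie in $\BB(A'r)$.
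\item[(F2)] For $g,h\in G$, the difference $(gzh)^{[l]}-z^{[l]}$ is a polynomial in $z^{[1]},\dots,z^{[l-1]}$ whose degree is bounded independently of $g$ and $h$.
\end{description}

We consider the following condition on $\mu$ and $X$.
\begin{description}
\item[(CLT)] The laws of $\delta_{1/\sqrt n}(S_ne^{-nX})$ converge weakly to a probability measure $\nu$.
\end{description}
The central limit theorem of \cite{BB1} states that (CLT) holds if $\mu$ has a finite second moment, $\bar\mu$ is not supported in an affine hyperplane, and $\bar X$ is the drift. When $\nu$ has a density $u$, we write
\[
 u_n(x)=n^{-D/2}\,u\bigl(\delta_{1/\sqrt n}(xe^{-nX})\bigr).
\]

\subsection{Main results}
\begin{definition}
The element $X$ is \emph{regular} if $\g^l\cap\g^{(i)}=\g^{l,i}$ for all $l,i\ge1$.
\end{definition}

\begin{remark}\label{rem:regular}
The element $X=0$ is regular, since then $\g^{l,i}=\g^{\max(l,i)}$. If $G$ is a Carnot group, that is, if $\g$ is graded and generated by its part of degree one, then every $X$ is regular. Indeed, all the spaces concerned are then spanned by brackets of elements of degree one, and the length of such a bracket is its degree. Every $X$ is also regular if $s\le3$. The identity is clear for $i\le l$ and for $l>s$, and for $l\le3$ a bracket of weight greater than $l$ has length at least $l$.
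\end{remark}

\begin{theorem}\label{thm:main}
Let $\mu$ be aperiodic, let $X$ be regular, and assume {\rm(CLT)}. Then $\nu$ has a continuous density $u$ vanishing at infinity, and for every $f\in C_c(G)$,
\begin{equation}\label{eq:main}
 \lim_{n\to\infty}\ n^{D/2}\sup_{g,h\in G}\left|\E f(gS_nh)-\int_Gf(gxh)\,u_n(x)\,dx\right|=0.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\mu$ be aperiodic with a finite second moment, and let $\bar X$ be its drift.
\begin{enumerate}
\item[\rm(1)] If $\mu$ is centered, or $G$ is a Carnot group, or $G$ has step at most three, then \eqref{eq:main} and \eqref{eq:llt} hold.
\item[\rm(2)] For every $G$ and every drift, $\|\mu^{*n}*\rho-u_n\|_{L^1}\to0$ for each probability density $\rho$ on $G$.
\end{enumerate}
\end{corollary}

The bound on the step in (1) is sharp.

\begin{theorem}\label{thm:example}
For every $p\ge2$ there are a simply connected nilpotent Lie group $G$ of step four, an aperiodic measure $\mu$ on $G$ with finite $p$th moment and drift $\bar X$, and a compact set $K$, such that
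\[
 \limsup_{n\to\infty}\ n^{D/2}\,\Prob(S_ne^{-nX}\in K)=\infty.
\]
\end{theorem}

Theorem~\ref{thm:main} rests on two statements about the following objects.

\begin{definition}
Let $r\ge1$ and $0<\varepsilon\le1$. Divide each side of $\BB(r)$ into equal intervals of length between $\varepsilon/2$ and $\varepsilon$. This divides the box into congruent cells $I=I^{[1]}\times\dots\times I^{[s]}$ with $I^{[l]}\subset V_l$. An \emph{$\varepsilon$-grid} in $\BB(r)$ is a choice of points $\gamma_I\in I$ such that $\gamma_I^{[l]}$ depends only on $I^{[1]},\dots,I^{[l]}$. Its \emph{random point} $\gamma$ is $\gamma_I$ for a uniformly chosen cell $I$.

A \emph{length function} is a continuous map $\ell:G\times\Z\to[0,\infty)$ which vanishes at the identity and satisfies $\ell(ab)\le\ell(a)+\ell(b)$ and $\ell(a^{-1})=\ell(a)$.
\end{definition}

\begin{theorem}\label{thm:grid}
Let $\mu$ be aperiodic, let $X$ be regular, and suppose that the sequence $\delta_{1/\sqrt n}(S_ne^{-nX})$ is tight. There is a constant $C$, and for each $\varepsilon\in(0,1]$ a number $r_0(\varepsilon)$, with the following property. If $r\ge r_0(\varepsilon)$ is an integer and $\ell$ is a length function such that
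\begin{equation}\label{eq:length}
 \E\,\ell(S_1,1)\le1,\qquad\E\,\ell(S_{r^2},r^2)\le r,
\end{equation}
then there is an $\varepsilon$-grid in $\BB(r)$ with $\ell(\gamma_I,0)\le Cr$ for all $I$.
\end{theorem}

It is essential that $C$ depends neither on $\varepsilon$ nor on $\ell$.

\begin{theorem}\label{thm:quad}
Let $f$ be a compactly supported Lipschitz function on $\g$. There is $C_f$ such that, for the random point $\gamma$ of any $\varepsilon$-grid in any $\BB(r)$ and a uniform point $W$ of $\BB(r)$,
\[
 \sup_{g,h\in G}\bigl|\E f(g\gamma h)-\E f(gWh)\bigr|\le C_f\,\varepsilon\,r^{-D},\qquad
 \sup_{g,h\in G}\bigl|\E f(g\gamma h)\bigr|\le C_f\,r^{-D}.
\]
\end{theorem}

These two theorems are proved in Sections~\ref{sec:grid} and~\ref{sec:quad}, independently of Section~\ref{sec:main}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Put $\chi_k=\max(0,1-|6k/n-3|)$ for $k\in\Z$. This sequence vanishes unless $n/3<k<2n/3$, and $\sum_k\chi_k^2\ge n/10$ for large $n$. Let $\kappa$ be a random integer with $\Prob(\kappa=k)$ proportional to $\chi_k^2$, and let $S'$, $S''$ be copies of the walk. For $0<\theta\le1/2$ let $r=\lfloor\theta\sqrt n\rfloor$, let $W$ be uniform in $\BB(r)$, and let $\gamma$ be the random point of a grid in $\BB(r)$ chosen below. All these variables are independent. We estimate the difference in \eqref{eq:main} by the sum of
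\begin{equation}\label{eq:split}
\begin{split}
 \Delta_1&=\bigl|\E f(gS_nh)-\E f(gS'_{n-\kappa}\gamma S''_\kappa h)\bigr|,\\
 \Delta_2&=\bigl|\E f(gS'_{n-\kappa}\gamma S''_\kappa h)-\E f(gS'_{n-\kappa}WS''_\kappa h)\bigr|,\\
 \Delta_3&=\Bigl|\E f(gS'_{n-\kappa}WS''_\kappa h)-\int f(gxh)u_n(x)\,dx\Bigr|.
\end{split}
\end{equation}

Let $\lambda(x)v(y)=v(x^{-1}y)$ be the regular representation on $L^2(G)$, and let $P=\E\lambda(x_1)$. Then $P$ is a contraction and $P^m=\E\lambda(S_m)$. The group $G\times\Z$ acts unitarily on $\ell^2(\Z;L^2(G))$ by $(\Pi(x,m)F)_k=\lambda(x)F_{k-m}$. We write $n'=\lfloor n/3\rfloor$.

\begin{lemma}\label{lem:energy}
There is a constant $C$ such that the following holds for $n\ge n_0(\theta,\varepsilon)$. For $v\in L^2(G)$ put $v_k=P^kv$ and $F=(\chi_kv_k)_k$. Then there is an $\varepsilon$-grid in $\BB(r)$ with
\begin{equation}\label{eq:invariance}
 \|\Pi(\gamma_I,0)F-F\|\le C\theta\sqrt n\,\|v_{n'}\|_2\qquad\text{for all }I.
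\end{equation}
\end{lemma}

\begin{proof}
We may assume $v_{n'}\ne0$, since otherwise $F=0$. Let $1\le m\le n/4$. The random vector $\lambda(S_m)v_k$ has norm $\|v_k\|_2$ and mean $v_{k+m}$. Hence
\[
 \E\|\Pi(S_m,m)F-F\|^2
 =\sum_k\chi_k^2\bigl(\|v_k\|_2^2-\|v_{k+m}\|_2^2\bigr)+\sum_k(\chi_k-\chi_{k+m})^2\|v_{k+m}\|_2^2.
\]
The norms $\|v_k\|_2$ decrease, so the first sum is at most $m\|v_{n'}\|_2^2$ by telescoping. The second has at most $n$ nonzero terms, each at most $(6m/n)^2\|v_{n'}\|_2^2$. The total is at most $10m\|v_{n'}\|_2^2$. Therefore
\[
 \ell(x,m)=\frac{\|\Pi(x,m)F-F\|}{\sqrt{10}\,\|v_{n'}\|_2}
\]
is a length function satisfying \eqref{eq:length}, and Theorem~\ref{thm:grid} applies.
\end{proof}

\begin{lemma}\label{lem:nash}
For $\psi\in C_c^\infty(G)$ and compact $K\subset G$ there are constants such that, for all $n\ge1$ and $g,h\in G$,
\begin{gather}
 \|P^n\lambda(h)\psi\|_2+\|(P^*)^n\lambda(h)\psi\|_2\le C_\psi\,n^{-D/4},\label{eq:L2}\\
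 \Prob(gS_nh\in K)\le C_K\,n^{-D/2}.\label{eq:conc}
\end{gather}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:energy} with $v=\lambda(h)\psi$ and $\varepsilon=1$. With $\check\psi(x)=\psi(x^{-1})$ we have
\[
 \bigl(\E\lambda(\gamma)v_k\bigr)(y)=\E\check\psi(y^{-1}\gamma S_kh).
\]
Conditioning on $S_k$ and using Theorem~\ref{thm:quad}, we bound this function by $Cr^{-D}$. Its $L^1$ norm is at most $\|\psi\|_1$, so its $L^2$ norm is at most $Cr^{-D/2}$. Thus $\|\E\Pi(\gamma,0)F\|\le C\sqrt n\,r^{-D/2}$. Since $\|F\|\ge\sqrt{n/10}\,\|v_n\|_2$, inequality \eqref{eq:invariance} gives
\[
 \|v_n\|_2\le C_1\theta\|v_{n'}\|_2+C_2r^{-D/2}.
\]
Fix $\theta$ so small that $4^{D/4}C_1\theta\le1/2$. Then $M_n=n^{D/4}\|v_n\|_2$ satisfies $M_n\le M_{n'}/2+C_3$ for $n\ge n_0$, with $C_3$ and $n_0$ independent of $h$. Also $M_n\le n^{D/4}\|\psi\|_2$ for all $n$. Hence $M_n$ is bounded uniformly in $h$.

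The adjoint $P^*$ belongs to the walk with steps $x_i^{-1}$, whose position at time $n$ has the law of $S_n^{-1}$. This walk satisfies the hypotheses of Theorem~\ref{thm:grid} with $-X$ in place of $X$: tightness follows from (F1) and $S_n^{-1}e^{nX}=\Ad(e^{-nX})(S_ne^{-nX})^{-1}$. This proves \eqref{eq:L2}.

For real $\varphi,\psi\in C_c^\infty(G)$ the function
\begin{equation}\label{eq:coefficient}
 f(x)=\langle\lambda(x)\psi,\varphi\rangle=\int\varphi(xy)\psi(y)\,dy
\end{equation}
satisfies $\E f(gS_nh)=\langle P^k\lambda(h)\psi,(P^*)^{n-k}\lambda(g^{-1})\varphi\rangle$ for $0\le k\le n$. Choose $\varphi,\psi\ge0$ with $f\ge1$ on $K$, and take $k=\lfloor n/2\rfloor$. This gives \eqref{eq:conc}.
\end{proof}

\begin{lemma}\label{lem:density}
The measure $\nu$ has a continuous density $u$ vanishing at infinity. If $p_{n,k,\theta}$ is the density of $\delta_{1/\sqrt n}(S'_{n-k}WS''_ke^{-nX})$, then
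\[
 \omega(\theta):=\limsup_{n\to\infty}\ \max_{n/3\le k\le2n/3}\|p_{n,k,\theta}-u\|_\infty\longrightarrow0\qquad(\theta\to0).
\]
\end{lemma}

\begin{proof}
Let $K$ be a compact neighbourhood of the identity. For an open set $O$, \eqref{eq:conc} gives
\[
 \Prob(S_ne^{-nX}\in O)\le\frac1{\operatorname{vol}K}\int_{OK}\Prob(S_ne^{-nX}\in yK^{-1})\,dy\le Cn^{-D/2}\operatorname{vol}(OK).
\]
Take $O=\delta_{\sqrt n}O_0$ with $O_0$ an open cube. By (F1) and (CLT), $\nu(O_0)\le C\operatorname{vol}O_0$. Hence $\nu$ has a bounded density $u$, and $u\in L^2$.

Put $A_n=A_{\sqrt n,\,1-k/n}$ and
\[
 Y_n=\delta_{1/\sqrt n}(S'_{n-k}e^{-(n-k)X}),\qquad Y'_n=A_n\delta_{1/\sqrt n}(S''_ke^{-kX}).
\]
The variable in the statement is the product, for the law $\cdot_{\sqrt n}$, of $Y_n$, a uniform point of $A_n\BB(r/\sqrt n)$, and $Y'_n$. Thus
\begin{equation}\label{eq:p}
 p_{n,k,\theta}(z)=\frac{\Prob\bigl(Y_n^{-1}\cdot_{\sqrt n}z\cdot_{\sqrt n}Y_n'^{-1}\in A_n\BB(r/\sqrt n)\bigr)}{\operatorname{vol}\BB(r/\sqrt n)}.
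\end{equation}
Consider a sequence with $n\to\infty$ and $k/n\to\tau\in[1/3,2/3]$. By (CLT), $Y_n$ and $Y_n'$ converge in law to the images of $\nu$ under $\delta_{\sqrt{1-\tau}}$ and $A_{\infty,1-\tau}\delta_{\sqrt\tau}$. Let $v_\tau$ and $v'_\tau$ be the densities of these images, and let $*$ denote convolution for $\cdot_\infty$. Applying (CLT) to $Y_n\cdot_{\sqrt n}Y'_n$ gives $u=v_\tau*v'_\tau$. As a convolution of two $L^2$ functions on a unimodular group, $u$ is continuous and vanishes at infinity.

Let $w_{\theta,\tau}$ be the uniform density on $A_{\infty,1-\tau}\BB(\theta)$. If $z_n\to z$, then \eqref{eq:p} at $z_n$ tends to $(v_\tau*w_{\theta,\tau}*v'_\tau)(z)$, because the limit laws are absolutely continuous and the boundary of a box is null. If $z_n\to\infty$, it tends to zero by tightness. The limit function is continuous and vanishes at infinity, so the convergence is uniform. It follows that
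\[
 \omega(\theta)\le\sup_\tau\|v_\tau*w_{\theta,\tau}*v'_\tau-u\|_\infty
 \le\sup_\tau\|v_\tau\|_2\,\|w_{\theta,\tau}*v'_\tau-v'_\tau\|_2.
\]
The families $(v_\tau)$ and $(v'_\tau)$ are compact in $L^2$, and the supports of $w_{\theta,\tau}$ shrink to the identity uniformly in $\tau$. Hence the right side tends to zero.
\end{proof}

We return to \eqref{eq:split}. Every element of $C_c(G)$ is a uniform limit of functions \eqref{eq:coefficient} supported in one compact set. By \eqref{eq:conc} and the boundedness of $u$, we may therefore assume that $f$ has the form \eqref{eq:coefficient}. Given $g,h$, put
\[
 F=\bigl(\chi_kP^k\lambda(h)\psi\bigr)_k,\qquad F'=\bigl(\chi_k(P^*)^{n-k}\lambda(g^{-1})\varphi\bigr)_k,
\]
and take the $\varepsilon$-grid which Lemma~\ref{lem:energy} provides for $F$. For each $z\in G$,
\[
 \langle\Pi(z,0)F,F'\rangle=\sum_k\chi_k^2\,\E f(gS'_{n-k}zS''_kh).
\]
By \eqref{eq:L2} and \eqref{eq:invariance} we have $\|F'\|\le Cn^{1/2-D/4}$ and $\|\Pi(\gamma_I,0)F-F\|\le C\theta n^{1/2-D/4}$. Hence $\Delta_1\le C\theta n^{-D/2}$. Conditioning on $\kappa,S',S''$ and using Theorem~\ref{thm:quad} gives $\Delta_2\le C\varepsilon r^{-D}$. Finally,
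\[
 \Delta_3\le n^{-D/2}\|f\|_1\max_{n/3\le k\le 2n/3}\|p_{n,k,\theta}-u\|_\infty.
\]
None of these bounds depends on $g$ or $h$. The upper limit of the expression in \eqref{eq:main} is thus at most
\[
 C\theta+C\varepsilon\theta^{-D}+\|f\|_1\,\omega(\theta),
\]
with $C$ independent of $\varepsilon$ and $\theta$. Letting first $\varepsilon\to0$ and then $\theta\to0$ proves the theorem.\qed

\section{Construction of the grids}\label{sec:grid}
In this section we prove Theorem~\ref{thm:grid}. Constants do not depend on $r$ or $\ell$, and they depend on $\varepsilon$ only where this is indicated. We use the Euclidean norms $\|\cdot\|$ defined by the basis $(e_a)$.

\begin{lemma}\label{lem:letters}
For each $\eta\in(0,1]$ there are $a_1,\dots,a_d\in G$ such that
\[
 \|\bar a_i-\eta\bar e_i\|<\frac\eta{2d},\qquad\|a_i\|+\ell(a_i,0)\le C(\eta).
\]
There is also $B\in G$ with $Be^{-r^2X}\in\BB(Cr)$ and $\ell(B,r^2)\le2r$.
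\end{lemma}

\begin{proof}
By aperiodicity, the differences of points of the support of $\bar\mu$ generate a dense subgroup of $V_1$. So there are finitely many points $y_j$ of this support, and integers $k_{ij}$, with $\sum_jk_{ij}=0$ and $\|\sum_jk_{ij}y_j-\eta\bar e_i\|<\eta/(2d)$. These inequalities persist when each $y_j$ varies in a small ball. Choose a bounded Borel set $O_j\subset G$ which projects into the $j$th ball and has $\mu(O_j)>0$. So far nothing depends on $\ell$. By \eqref{eq:length}, $O_j$ contains a point $z_j$ with $\ell(z_j,1)\le1/\mu(O_j)$. Put $a_i=\prod_jz_j^{k_{ij}}$.

By tightness, $S_{r^2}e^{-r^2X}\in\BB(Cr)$ with probability at least $3/4$. By Markov's inequality, $\ell(S_{r^2},r^2)\le2r$ with probability at least $1/2$. Let $B$ be a value of $S_{r^2}$ with both properties.
\end{proof}

From now on $a_1,\dots,a_d$ are the elements obtained for $\eta=1$. Their images form a basis of $V_1$ in which the $\bar e_i$ have bounded coordinates. Note that
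\begin{equation}\label{eq:B}
 \bar B=r^2\bar X+O(r).
\end{equation}

Call $z\in G$ \emph{$A$-short} if $z\in\BB(Ar)$ and $\ell(z,0)\le Ar$. We say \emph{short} if $A$ is a constant. The powers $a_i^t$, for integers $t=O(r)$, are short. By (F1), inverses and products of boundedly many short elements are short, and so is $BzB^{-1}$ if $z$ is short. Write $(x,y)=xyx^{-1}y^{-1}$. It follows that a commutator
\begin{equation}\label{eq:commutator}
 (z_1,(z_2,\dots,(z_{l-1},z_l)\dots)),\qquad l\le s,
\end{equation}
is short if $z_l$ is short and each other entry is either short or equal to $B$. This commutator lies in $G^l$, and its $l$th layer is the corresponding bracket of $\bar z_1,\dots,\bar z_l$.

\begin{lemma}\label{lem:layer}
For each $A$ there is $A'$, independent of $\varepsilon$, such that the following holds for $r\ge r_0(A,\varepsilon)$. If $v\in V_l$ has coordinates $|v_a|\le Ar^{w_a}$, there is an $A'$-short element $z\in G^l$ with $\|z^{[l]}-v\|\le\varepsilon/4$.
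\end{lemma}

\begin{proof}
For $0\le j\le l-1$ let $U_j\subset V_l$ be spanned by the images of the brackets of length $l$ with at least $j$ marked entries. Then $V_l=U_0\supset\dots\supset U_{l-1}$. Say that a vector has \emph{type $j$} if it can be written as
\[
 \sum_{i=0}^jr^{l+i}v_i,\qquad v_i\in U_i,\quad\|v_i\|=O(1).
\]
If $l_a=l$, then $e_a\in\g^l\cap\g^{(w_a)}=\g^{l,w_a}$ by regularity, so $w_a\le2l-1$ and the image of $e_a$ lies in $U_{w_a-l}$. Therefore $v$ has type $l-1$. This is the only use of regularity.

For a word $\beta\in\{0,\dots,d\}^l$ whose last letter is not $0$, let $\beta(y)\in V_l$ be the bracket obtained by substituting $y\in V_1$ for the letter $0$ and $\bar a_i$ for each letter $i\ge1$. Suppose that $\beta$ has exactly $j$ zeros. By expansion in base $r$, an integer $t=O(r^{l-j})$ is a sum of $l-j$ products of $l-j$ integers of size $O(r)$. Using these integers as exponents of the $a_i$ in \eqref{eq:commutator}, we see that $t\beta(\bar B)$ is the $l$th layer of a short element of $G^l$.

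Now let a vector have type $j$, with top term $r^{l+j}v_j$. We can write $v_j=\sum_\beta c_\beta\beta(\bar X)$ with bounded coefficients, where $\beta$ runs over the words with exactly $j$ zeros. Put $t_\beta=\lfloor c_\beta r^{l-j}\rfloor$ and subtract $\sum_\beta t_\beta\beta(\bar B)$. We have
\[
 r^{l+j}c_\beta\beta(\bar X)-t_\beta\beta(\bar B)
 =(c_\beta r^{l-j}-t_\beta)\,r^{2j}\beta(\bar X)-t_\beta\bigl(\beta(\bar B)-r^{2j}\beta(\bar X)\bigr).
\]
Let $j\ge1$. The first term on the right has type $j-1$, because $2j\le l+j-1$ and $U_j\subset U_{j-1}$. By \eqref{eq:B}, the difference $\beta(\bar B)-r^{2j}\beta(\bar X)$ is a sum over $i<j$ of vectors of $U_i$ of size $O(r^{j+i})$. So the second term has type $j-1$ as well. For $j=0$ the right side is bounded.

Descending from $j=l-1$ to $j=0$ and multiplying the elements used, we obtain a short $z'\in G^l$ with $\|z'^{[l]}-v\|=O(1)$. No constant so far depends on $\varepsilon$.

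To remove the bounded error, take elements $a'_i$ from Lemma~\ref{lem:letters} with $\eta=c\varepsilon$. The brackets of length $l$ in the $\bar a'_i$ span $V_l$ and have size $O(\eta)$. Express $v-z'^{[l]}$ through them, with coefficients bounded in terms of $\varepsilon$, and round the coefficients to integers. The rounding error is at most $\varepsilon/4$ if $c$ is a small constant. The corresponding product $z''\in G^l$ of powers of commutators satisfies $\|z''\|+\ell(z'',0)\le C(\varepsilon)$, so it is $1$-short for large $r$. Put $z=z'z''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
For a cell $I$ we construct short elements $\gamma_{I,0},\dots,\gamma_{I,s}$ such that $\gamma_{I,l}$ depends only on $I^{[1]},\dots,I^{[l]}$ and has its first $l$ layers in these sets. Let $\gamma_{I,0}$ be the identity. Given $\gamma_{I,l-1}$, let $v$ be the center of $I^{[l]}$ minus $\gamma_{I,l-1}^{[l]}$. Since $\gamma_{I,l-1}$ is short, Lemma~\ref{lem:layer} applies to $v$ and gives a short $z\in G^l$. Put $\gamma_{I,l}=\gamma_{I,l-1}z$. Multiplication by $z$ leaves the first $l-1$ layers unchanged and adds $z^{[l]}$ to the $l$th, which therefore lies in $I^{[l]}$. The points $\gamma_I=\gamma_{I,s}$ form the required grid.
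\end{proof}

\section{The quadrature estimate}\label{sec:quad}
When $g$ or $h$ is large, the support of $z\mapsto f(gzh)$ can be much thinner than a cell. We therefore compare sum and integral one layer at a time. We use the following case of Wongkew's theorem \cite{Wongkew}: inside a ball of radius $R$ in $\R^m$, the $t$-neighbourhood of the zero set of a nonzero polynomial of degree at most $q$ has volume at most $C(m,q,R)\,t$.

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
The second bound follows from the first, since $|\E f(gWh)|\le r^{-D}\|f\|_1$. Write $\BB(r)=H_1\times\dots\times H_s$ with $H_l\subset V_l$. Take $\gamma$ and $W$ independent, and let $Z_l$ have its first $l$ layers from $\gamma$ and the others from $W$. Then $Z_0=W$ and $Z_s=\gamma$, so it suffices to compare $\E f(gZ_lh)$ with $\E f(gZ_{l-1}h)$.

Condition on $I^{[1]},\dots,I^{[l-1]}$. This fixes the common first $l-1$ layers of $Z_{l-1}$ and $Z_l$ and, by (F2), the first $l-1$ layers $y^{[<l]}$ of $y=gzh$. Both conditional expectations vanish unless $y^{[<l]}$ lies in a bounded set determined by $f$. By (F2), this confines each of $\gamma^{[1]},\dots,\gamma^{[l-1]}$ in turn to a ball of bounded radius determined by its predecessors. The probability of that event is at most $C\prod_{i<l}(\operatorname{vol}H_i)^{-1}$.

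On this event, change variables from the upper layers $z^{[>l]}$ to $y^{[>l]}$, for each fixed $\zeta=z^{[l]}$. The Jacobian is one. The conditional expectation for $Z_{l-1}$ becomes
\begin{equation}\label{eq:inner}
 \prod_{i\ge l}(\operatorname{vol}H_i)^{-1}\int dy^{[>l]}\int_{H_l}
 f\bigl(y^{[<l]},\zeta+c,y^{[>l]}\bigr)\,\mathbf 1\bigl\{|z_a|\le r^{w_a}\text{ whenever }l_a>l\bigr\}\,d\zeta.
\end{equation}
Here $c$ is a fixed vector, $y^{[>l]}$ may be restricted to a bounded set, and the $z_a$ are coordinates of $g^{-1}yh^{-1}$, hence polynomials of bounded degree in $\zeta$. The conditional expectation for $Z_l$ is the same expression with the inner integral replaced by a Riemann sum having one node in each $I^{[l]}$.

Fix $y^{[>l]}$. Only the sets $I^{[l]}$ in a ball of bounded radius about $-c$ contribute. If $I^{[l]}$ meets the zero set of no nonzero polynomial among the $z_a\pm r^{w_a}$, then the indicator is constant on it, and the oscillation of the integrand is at most $C\varepsilon$. The remaining sets have total volume at most $C\varepsilon$, by Wongkew's theorem. Thus the Riemann sum differs from the inner integral in \eqref{eq:inner} by at most $C\varepsilon$. Collecting the factors,
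\[
 |\E f(gZ_lh)-\E f(gZ_{l-1}h)|\le\frac{C\varepsilon}{\operatorname{vol}\BB(r)}\le C\varepsilon r^{-D}.\qedhere
\]
\end{proof}

\section{Total variation and Corollary~\ref{cor:main}}
Under the hypotheses of the corollary, (CLT) holds by \cite{BB1}. In case (1), Theorem~\ref{thm:main} applies by Remark~\ref{rem:regular}. Taking $g$ to be the identity and $h=e^{-nX}$ gives \eqref{eq:llt}, since $u$ is continuous.

For (2), let $R$ have density $\rho$ and be independent of the walk. We must prove that the law of
\[
 Y_n=\delta_{1/\sqrt n}(S_nRe^{-nX})
\]
tends to $\nu$ in total variation. By (F1), $\delta_{1/\sqrt n}\Ad(e^{nX})x=A_{\sqrt n,1}\delta_{1/\sqrt n}x$ tends to the identity, uniformly for $x$ in a compact set. In particular the law of $Y_n$ tends to $\nu$ weakly.

Suppose first that $X$ is regular. By approximation in $L^1$ we may take $\rho\in C_c(G)$. The density of $S_nR$ at $x$ is $\E\check\rho(x^{-1}S_n)$, so \eqref{eq:main} gives $\|\mu^{*n}*\rho-u_n*\rho\|_\infty=o(n^{-D/2})$. By the preceding observation and the continuity of $u$, the density of $Y_n$ converges pointwise to $u$. Scheff\'e's lemma gives convergence in $L^1$.

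In general, let $\mathfrak f$ be the free nilpotent Lie algebra of step $s$ on generators $\hat e_1,\dots,\hat e_d$, and let $\Phi:\mathfrak f\to\g$ be the homomorphism with $\Phi\hat e_i=e_i$. Lift $X$ to $\hat X$ in the span of the generators. Then $\Phi(\mathfrak f^{(i)})=\g^{(i)}$. Choose a linear section $\sigma$ of $\Phi$ with $\sigma e_i=\hat e_i$ for $i\le d$ and $\sigma e_a\in\mathfrak f^{(w_a)}$ for all $a$. The image $\hat\mu$ of $\mu$ under $\sigma$ has the same abelianization as $\mu$. It has a finite second moment, because $|\sigma x|\le C(1+|x|)$. Let $\hat R$ be the sum of $\sigma R$ and an independent variable with a density on $\ker\Phi$.

The group of $\mathfrak f$ is a Carnot group. By the first case, the law of the corresponding variable $\hat Y_n$ converges in total variation to an absolutely continuous measure $\hat\nu$. We have $Y_n=\Phi_n\hat Y_n$, where $\Phi_n=\delta_{1/\sqrt n}\Phi\hat\delta_{\sqrt n}$. These linear maps converge to the map $\Phi_\infty$ induced by $\Phi$ on the successive quotients of the weight filtrations, which is surjective. If $\Psi$ is a right inverse of $\Phi_\infty$, then $\Phi_n=\Phi_\infty M_n$ with $M_n=\mathrm{Id}+\Psi(\Phi_n-\Phi_\infty)\to\mathrm{Id}$. The images of $\hat\nu$ under $M_n$ tend to $\hat\nu$ in total variation. Hence the law of $Y_n$ converges in total variation, and its limit must be $\nu$.\qed

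\section{An example of step four}
We prove Theorem~\ref{thm:example}. In the example a rare large step shears the group in such a way that the leading fluctuation of one coordinate is cancelled.

\subsection{An exceptionally well approximable quadratic form}
Let $E=\R^{20}$, with standard coordinates $t$, $b^{(0)}=(b^{(0)}_1,\dots,b^{(0)}_9)$, $c^{(0)}=(c^{(0)}_1,\dots,c^{(0)}_9)$ and $z$. Put
\[
 Q_1=2,\qquad Q_{j+1}=2^{Q_j},\qquad n_j=Q_j^4,\qquad T_j=Q_j^{10}=n_j^{5/2}.
\]
With the convention $c_0^{(j)}=t$, define linear forms on $E$ by
\[
 b_i^{(j)}=b_i^{(j-1)}+Q_j^{i-10}t,\qquad c_i^{(j)}=c_i^{(j-1)}-Q_j^{-1}c_{i-1}^{(j-1)}\qquad(1\le i\le9).
\]
Each substitution has determinant one and differs from the identity by $O(1/Q_j)$. So $b^{(j)}$ and $c^{(j)}$ converge, with error $O(1/Q_{j+1})$, to forms $b$ and $c$ such that $(t,b,c,z)$ is a coordinate system. Put $q=b\cdot c$. Telescoping gives $\sum_iQ_j^{i-10}c_i^{(j)}=c_9^{(j-1)}/Q_j-t/T_j$, and therefore
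\begin{equation}\label{eq:qj}
 q_j:=b^{(j)}\cdot c^{(j)}+\frac{t^2}{T_j}=b^{(j-1)}\cdot c^{(j)}+\frac{t\,c_9^{(j-1)}}{Q_j}.
\end{equation}
In the standard coordinates, the forms of stage $j-1$ have the common denominator $L_j=(Q_1\cdots Q_{j-1})^9=n_j^{o(1)}$. By the last expression in \eqref{eq:qj}, the coefficients of $q_j$ have the common denominator $Q_jL_j^2=n_j^{1/4+o(1)}$.

\subsection{The group and the measure}
Let $\mathcal P$ be the space of polynomials on $E$ with the following basis. The weight listed is one plus the degree, where $t$ is given degree two and $b_i,c_i,z$ degree one.
\[
\begin{array}{l|cccccc}
\text{polynomials}&1&t&b_i,\,c_i,\,z&zb_i,\,zc_i&q&t^2+zq\\\hline
\text{number}&1&1&19&18&1&1\\
\text{weight}&1&3&2&3&3&5
\end{array}
\]
The space $\mathcal P$ is closed under differentiation, so $E$ acts unipotently on its dual by $(\tau_\xi a)(F)=a(F(\cdot+\xi))$. If $\mathrm{ev}_\xi$ denotes evaluation at $\xi$, then $\tau_\xi\mathrm{ev}_0=\mathrm{ev}_\xi$. Fix an integer $J\ge20(p+21)$ and let
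\[
 G=(\mathcal P^*)^J\rtimes E,\qquad(a,\xi)(a',\xi')=(a+\tau_\xi a',\xi+\xi').
\]
This group has step four, since the largest ordinary degree in $\mathcal P$ is three. The derivatives of $\mathrm{ev}_0$ span $\mathcal P^*$, so the abelianization map is $(a,\xi)\mapsto(a(1),\xi)\in\R^J\times E$.

Let $X\in E$ be the vector with $t=1$ and $b=c=z=0$. For $i\ge2$, the part of $\g^{(i)}$ in each copy of $\mathcal P^*$ is spanned by the derivatives of $\mathrm{ev}_0$ of order at least $i-1$, a derivative in $t$ counting twice. It is thus the annihilator of the listed polynomials of weight less than $i$. The listed weights add up to $104$, and so
\begin{equation}\label{eq:D}
 D=20+104J.
\end{equation}

Let $\xi=\xi^0+\xi^1+\xi^2$ have the following independent summands, described in the standard coordinates.
\begin{itemize}
\item $\xi^0$ is bounded, takes values in $\Z^{20}$, and has mean $X$.
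\item For each $j$, with probability $T_j^{-p-1}$, $\xi^1$ is drawn uniformly from $\Z^{20}\cap[-2T_j,2T_j]^{20}$. Otherwise it is zero.
\item For each $j$, with probability $n_j^{-2}$, $\xi^2$ is $2^{-j}$ times a uniformly chosen signed unit coordinate vector. Otherwise it is zero.
\end{itemize}
Let $\eta$ be a symmetric real variable with $|\eta|=2^{-j}$ with probability $n_j^{-2}$ for each $j$, and $|\eta|=1$ otherwise. Let $\alpha\in\R^J$ be independent of $\xi$, with independent coordinates distributed as the difference $\eta-\eta'$ of two independent copies of $\eta$. We take $\mu$ to be the law of $(\alpha\otimes\mathrm{ev}_0,\xi)$.

The differences of points in the support of $\bar\mu$ generate all dyadic vectors, so $\mu$ is aperiodic. Its drift is $\bar X$. Its $p$th moment is finite by (F1), because $\alpha$ is bounded and $\sum_jT_j^{-1}<\infty$. With $\Xi_i=\xi_1+\dots+\xi_i$ we have
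\begin{equation}\label{eq:walk}
 S_ne^{-nX}=\Bigl(\sum_{i=1}^n\alpha_i\otimes\mathrm{ev}_{\Xi_{i-1}},\ \Xi_n-nX\Bigr).
\end{equation}

\subsection{The probability of return}
Let $j$ be large, $n=n_j$ and $T=T_j$. Let $e_z$ be the last standard basis vector. Consider the event $\mathcal E$ that
\begin{gather*}
 \xi_1=Te_z,\qquad\|\Xi_n-nX\|_\infty\le1,\\
 \Xi_i\in2^{-j}\Z^{20}\quad\text{and}\quad\|\Xi_i-Te_z-iX\|\le C\sqrt n\qquad(1\le i<n).
\end{gather*}
The first step has the required value with probability at least $c_0T^{-p-21}$, for a constant $c_0>0$. Given this, the conditions on the second line have probability at least $1/2$ if $C$ is large, by Kolmogorov's inequality and because $n\sum_{i\ge j}n_i^{-2}\to0$. The last step then only has to equal a prescribed integer vector of size $T+O(\sqrt n)$. Hence
\begin{equation}\label{eq:event}
 \Prob(\mathcal E)\ge\tfrac12c_0^2\,T^{-2(p+21)}=\tfrac12c_0^2\,n^{-5(p+21)}.
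\end{equation}

Fix a path in $\mathcal E$, and put $z'=z-T$. At $\Xi_1,\dots,\Xi_{n-1}$ we have $t=O(n)$ and $b,c,z'=O(\sqrt n)$. At these points \eqref{eq:qj} gives
\[
 t^2+Tq-Tq_j=T\bigl(q-b^{(j)}\cdot c^{(j)}\bigr)=O(Tn^2/Q_{j+1})=O(1).
\]
Consequently
\begin{equation}\label{eq:cancel}
 q-q_j=O(n^{-1/2}),\qquad q_j=O(n),\qquad t^2+zq-Tq_j=z'q+O(1)=O(n^{3/2}).
\end{equation}

For a polynomial $F$ put $\Sigma(F)=\sum_{i=2}^n\eta_iF(\Xi_{i-1})$, where the $\eta_i$ are independent copies of $\eta$. We record the following data, some exactly and the others through their integer parts.
\[
\begin{array}{l|l|l}
F&\text{record of }\Sigma(F)&\text{number of typical values}\\\hline
1&\text{exact}&n^{1/2+o(1)}\\
(t,b,c)&\text{exact}&n^{3/2+18+o(1)}\\
q_j&\text{exact}&n^{3/2+1/4+o(1)}\\
z'&\text{integer part}&O(n)\\
(z'b,z'c)&\text{integer part}&O(n^{27})\\
q-q_j&\text{integer part}&O(1)\\
t^2+zq-Tq_j&\text{integer part}&O(n^2)
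\end{array}
\]
Here a value is \emph{typical} if it occurs when all $\eta_i$ lie in $2^{-j}\Z$ and $|\Sigma(F)|\le C\sqrt n\max_{1\le i<n}|F(\Xi_i)|$ for each scalar $F$ in the table. By Chebyshev's inequality this has probability at least $1/2$. The counts follow from \eqref{eq:cancel}, from the bound on the denominator of $q_j$, and from $2^j=n^{o(1)}$. For the second row, note that $\Sigma(t,b,c)$ lies in the image of $4^{-j}\Z^{19}$ under a fixed invertible matrix.

There are thus at most $n^{52-1/4+o(1)}$ typical records. By the Cauchy--Schwarz inequality, two independent copies $\Sigma$ and $\Sigma'$ have the same record with probability at least $n^{-52+1/4-o(1)}$. In that case $\Sigma-\Sigma'$ vanishes on $1,t,b,c,q_j$ and is at most one in absolute value on the other entries of the table. Since
\[
 z=z'+T,\qquad zb=z'b+Tb,\qquad zc=z'c+Tc,
\]
it is then at most one in absolute value on every basis polynomial of $\mathcal P$.

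Given the path, the $J$ components of $\sum_{i=2}^n\alpha_i\otimes\mathrm{ev}_{\Xi_{i-1}}$ are independent copies of $\Sigma-\Sigma'$. The term $i=1$ in \eqref{eq:walk} is bounded. By \eqref{eq:D} and \eqref{eq:event}, there is therefore a compact set $K$, independent of $j$, such that
\[
 n^{D/2}\,\Prob(S_ne^{-nX}\in K)\ge n^{10+J/4-5(p+21)-o(1)}\ge n^{10-o(1)}\qquad(n=n_j).
\]
This proves Theorem~\ref{thm:example}.\qed

\end{document}
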